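\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{lmodern}
\usepackage[textwidth=14cm,hcentering]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\title{Semisimplicial types are not definable\\ in homotopy type theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{warn}[thm]{Warning}

\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\Cat}{\mathbf{Cat}}
\newcommand{\Ss}{\mathbf S}
\newcommand{\PrL}{\mathbf{Pr}^L}
\newcommand{\Psh}{\mathbf{Psh}}
\newcommand{\Sh}{\mathbf{Sh}}
\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\id}{\mathrm{id}}
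\newcommand{\map}{\operatorname{map}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\SST}{\mathsf{SST}}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\Hh}{\mathcal H}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\maketitle

\begin{abstract}
We prove that homotopy type theory cannot define semisimplicial types, even with excluded middle and the axiom of choice. To do so we construct, for every $m$, an $\infty$-topos with an autoequivalence which is the identity on the homotopy $m$-category and yet moves a finite diagram.
\end{abstract}

\section*{Introduction}
A semisimplicial set is a sequence of sets with face maps satisfying some equations. When sets are replaced by homotopy types, the equations become homotopies, these must be compatible up to further homotopies, and the list of data never ends. In set-theoretic foundations one handles this with strict models, such as quasi-categories. Homotopy type theory \cite{HoTT} cannot fall back on these. Everything one can say in it is homotopy invariant, and a definition, being a finite text, spells out only finitely many homotopies.

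A finite text may still capture infinitely many coherences, because these sometimes come for free. An $\infty$-group, for example, can be defined as a pointed connected type. In $\infty$-category theory, Ramzi's proof that the Yoneda embedding is natural rests on a rigidity theorem in the same spirit: an endofunctor of $\Cat_\infty$ which is isomorphic to the identity on the homotopy category is equivalent to the identity \cite[Theorem 2.2]{Ram}. One might hope that homotopy theory is always rigid enough for some such trick to work.

The standard test of this hope is the problem of \emph{semisimplicial types}. For each fixed $n$, one can write down a type $\SST_n$ whose elements consist of a type of points, a family of types of edges, a family of types of triangles, and so on up to dimension $n$. The problem is to do this uniformly, that is, to define a family $S:\N\to\U$ with $S(n)\simeq\SST_n$ for each $n$. It goes back to Voevodsky and Lumsdaine, and to the 2012--13 special year on univalent foundations. It is the basic obstacle to developing higher category theory in homotopy type theory \cite{CK,Buc}, and to interpreting type theory in itself \cite{ShuEat,Kra}. There are solutions if identity proofs are unique \cite{Her}, and in extensions of the theory designed for the purpose \cite{ACKS,KS}. For homotopy type theory itself a negative answer has been widely expected, but to our knowledge no proof was known. One difficulty is that the family $S$ does exist in every $\infty$-topos.

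We prove that the answer is negative. In fact, no closed type contains infinitely many of the $\SST_n$ as subtypes or as retracts (Theorem \ref{thm:main}). This rules out the family $S$, a type of untruncated semisimplicial types, and an interpreter of type theory in itself (Corollary \ref{cor:main}). Adding excluded middle and the axiom of choice does not help (Corollary \ref{cor:classical}).

The main new ingredient is that the analogue of Ramzi's rigidity theorem fails for $\infty$-topoi, at every finite level of coherence (Theorem \ref{thm:nonrigid}). We build autoequivalences $\alpha_n$ of $\infty$-topoi $\F_n$ such that $\alpha_n$ is the identity on the homotopy $(n-2)$-category, but moves an $n$-dimensional semisimplicial object. As $n$ goes to infinity, $\alpha_n$ becomes coherently trivial. The equivariant objects on which the action is trivial at infinity form a model of type theory, and none of them can contain all the $\SST_n$.

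The passage to infinity is modelled on the ultraproducts of Barthel, Schlank and Stapleton \cite{BSS} and on Rasekh's filter quotients \cite{Ras}. To interpret type theory in the resulting $\infty$-category we use Shulman's strict universes \cite{Shu} and the Yoneda embedding, following an idea of Cherradi \cite{Che}. This is done in the appendix.

\section*{Conventions}
Our reference for $\infty$-categories is \cite{HTT}. As usual in the semantics of universes, we work in ZFC with an unbounded supply of inaccessible cardinals.

We write $\Ss$ for the $\infty$-category of spaces. The tensor product $\otimes$ of $\PrL$ computes products of $\infty$-topoi. The homotopy $m$-category $ho_m(C)$ is obtained by $(m-1)$-truncating the mapping spaces of $C$. A space is $k$-connected if its $k$-truncation is contractible. An $n$-truncated semisimplicial object is a contravariant functor on the category of the ordinals $[0],\dots,[n]$ and injective monotone maps.

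For an object $Z$ of an $\infty$-topos $\mathcal X$ and an $E_\infty$-ring $R$, we put $\Mod_R(Z)=\mathcal X_{/Z}\otimes\Mod_R$. For $f:Z'\to Z$, the functor $f^*$ has a left adjoint $f_!$ satisfying base change and the projection formula, and we write $R[Z']=f_!R$. Finally, $C(K,\Lambda)$ is the group of locally constant functions $K\to\Lambda$.

\section{Preliminaries on semisimplicial types}
We begin by fixing the theory, and the types that it is asked to define.

\begin{defn}
By \emph{HoTT} we mean intensional Martin-L\"of type theory with:
\begin{itemize}
\item $\Pi$-types with function extensionality, $\Sigma$-types, a unit type and identity types;
\item the empty type, binary sums, natural numbers, $W$-types and pushouts, which we call the \emph{inductive types};
\item an increasing sequence of univalent universes $\U_0,\U_1,\dots$, presented \`a la Tarski, each closed under all of the above and each an element of the next.
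\end{itemize}
Computation rules are judgmental for point constructors, and propositional for the path constructor of the pushout.
\end{defn}
This is the theory of \cite{HoTT}, with pushouts as the basic higher inductive type. Spheres, quotients and truncations can be built from them \cite{Rij}.

\begin{defn}
For an external natural number $n$, let $\SST_n$ be the iterated $\Sigma$-type of tuples $(A_0,\dots,A_n)$ with $A_k:M_k\to\U_0$. Here $M_k$, the type of boundaries of $k$-simplices, is the iterated $\Sigma$-type with one variable
\[x_\sigma:A_{|\sigma|-1}\big((x_\tau)_{\emptyset\neq\tau\subsetneq\sigma}\big)\]
for each nonempty proper subset $\sigma\subset[k]$. Thus $M_0=1$ and $M_1=A_0\times A_0$.
\end{defn}

Our model will be an $\infty$-category of the following kind. The definition is a variant of the notion of elementary $\infty$-topos.

\begin{defn}\label{defn:logical}
A \emph{logical $\infty$-category} is a finitely complete, locally cartesian closed $\infty$-category with an increasing sequence of classes of morphisms, called \emph{$i$-small} for $i\in\N$, such that:
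\begin{enumerate}
\item each slice has finite colimits, a natural numbers object and $W$-types (initial algebras for polynomial endofunctors), and base change preserves them;
\item the $i$-small morphisms contain the equivalences, and are closed under base change, composition, diagonals, dependent products and the constructions in (1);
\item the $\infty$-category of $i$-small morphisms and cartesian squares has a terminal object $\widetilde U_i\to U_i$, and $U_i\to1$ is $(i+1)$-small.
\end{enumerate}
A functor is \emph{logical} if it preserves finite limits, dependent products, the constructions in (1), the $i$-small morphisms, and the terminal objects in (3).
\end{defn}

\begin{ex}\label{ex:topos}
Let $\kappa_0<\kappa_1<\cdots$ be sufficiently large inaccessible cardinals. An $\infty$-topos is logical if we declare the relatively $\kappa_i$-compact morphisms to be $i$-small, with $U_i$ the object classifier of \cite[Section 6.1.6]{HTT}. Initial algebras are built by transfinite iteration, which commutes with base change. Over a $\kappa_i$-compact base, all the constructions in (2) take place below the inaccessible $\kappa_i$. Every autoequivalence is logical.
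\end{ex}

\begin{lm}\label{lm:limits}
Limits and filtered colimits in $\Cat_\infty$ of logical $\infty$-categories along logical functors are logical, and so are the projections and coprojections. A morphism in a limit is $i$-small if its components are, and a morphism in a filtered colimit is $i$-small if it is so at some stage.
\end{lm}
\begin{proof}
Each structure in Definition \ref{defn:logical} is an initial or terminal object in an $\infty$-category of finite diagrams extending some given data. These diagrams, and the maps between them, may be required to have certain parts which are $i$-small, or are finite limits, or are dependent products. Treat finite limits first, dependent products second, and the rest last. At each step, forming the $\infty$-category of diagrams then commutes with the limit or filtered colimit in question.

Now initial or terminal objects that are preserved by all transition functors give such an object in the limit, and in the filtered colimit. The closure conditions are checked on components, respectively at some stage.
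\end{proof}

In a logical $\infty$-category $C$, we define objects $S_n$ and $n$-truncated semisimplicial objects $T_\bullet$ of $C_{/S_n}$ by recursion, starting from $S_{-1}=1$. Let $M\to S_{n-1}$ be the $n$-th matching object of $T_\bullet$, which is a finite limit. Let $S_n\to S_{n-1}$ be the object of fiberwise maps $M\to U_0$. Over $S_n$, pulling back $\widetilde U_0$ along the evaluation map gives a morphism $T_n\to M$.

Extending a diagram from level $n-1$ to level $n$ amounts to giving an object over its matching object \cite[Section A.2.9]{HTT}. So this defines $T_\bullet$. It also shows that every $n$-truncated semisimplicial object of $C$ with $0$-small matching maps is equivalent to $x^*T_\bullet$ for some $x:1\to S_n$. Logical functors preserve $S_n$ together with $T_\bullet$.

The following is proved in the appendix.

\begin{prop}\label{prop:interpret}
Let $C$ be a logical $\infty$-category. HoTT has an interpretation in which closed types denote objects of $C$, functions between them denote morphisms, and the type formers and universes denote the corresponding structure of $C$. The type $\SST_n$ denotes $S_n$.
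\end{prop}

\section{The proof}
\subsection{A result of Joyal--Hoyois, and a cohomology class}
We need two known inputs. The first is a form of Joyal's observation that parametrized stable objects form an $\infty$-topos; see Hoyois \cite{Hoy} for a more general statement.

\begin{lm}\label{lm:locus}
Let $\E$ be an $\infty$-topos, and let $\M$ be a limit-preserving functor from $\E\op$ to presentable stable $\infty$-categories and left adjoints. Suppose that the functors $f^*=\M(f)$ have left adjoints $f_!$ satisfying base change. Let $\F$ be the $\infty$-category of pairs $(B,V)$ with $B\in\E$ and $V\in\M(B)$, where a map $(B',V')\to(B,V)$ consists of $f:B'\to B$ and $V'\to f^*V$. Then $\F$ is an $\infty$-topos.
\end{lm}
\begin{proof}
It is presentable by \cite[Theorem 10.3]{GHN}. By \cite[Theorems 6.1.0.6 and 6.1.3.9]{HTT}, it suffices to show that slicing turns colimits into limits.

The colimit $(B,V)$ of a diagram $(B_a,V_a)$ is given by $B=\colim B_a$ and $V=\colim f_{a!}V_a$, where $f_a:B_a\to B$. Taking cofibers identifies $\F_{/(B,V)}$ with the $\infty$-category of triples
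\[g:B'\to B,\qquad W\in\M(B'),\qquad g^*V\to W.\]
In these terms, base change in $\F$ acts on $B'$ and $W$ by pullback. The first entry satisfies descent because $\E$ is an $\infty$-topos, and the second because $\M$ preserves limits. The third does because base change gives $g^*V=\colim f'_{a!}g_a^*V_a$, where $f'_a$ and $g_a$ are the projections from $B'\times_BB_a$.
\end{proof}

The second input is that locally profinite spaces can have cohomology in high degrees, although their compact subsets have none. This goes back to Wiegand \cite{Wie}; see also Aoki \cite{Aok}. We include a proof, by a counting argument in the style of Sierpi\'nski and Kuratowski.

\begin{lm}\label{lm:class}
For every $n\geq1$, there is an open subset $X$ of a profinite set with $H^n(X;\Q)\neq0$.
\end{lm}
\begin{proof}
Let $N_k$ be a discrete set of cardinality $\aleph_k$, with one-point compactification $N_k^+$. Let $X$ be the complement of $(\infty,\dots,\infty)$ in $N_0^+\times\dots\times N_n^+$, and cover it by the open sets $\{x_k\neq\infty\}$. Their intersections are disjoint unions of profinite sets, so they have no higher cohomology. The \v Cech complex therefore identifies $H^n(X;\Q)$ with the functions $N_0\times\dots\times N_n\to\Q$, modulo the sums $f_0+\dots+f_n$ in which $f_k$ is constant outside a finite set on each line in the $k$-th direction.

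Choose $\chi_k:N_k\to\{0,1\}$ taking each value $\aleph_k$ times. Suppose that the function $\chi_0(x_0)\cdots\chi_n(x_n)$ is such a sum. The exceptional sets of $f_n$ on all the lines have a union of cardinality less than $\aleph_n$. Pick $s,t\in N_n$ outside this union with $\chi_n(s)=1$ and $\chi_n(t)=0$. Subtracting the restriction to $x_n=t$ from the restriction to $x_n=s$ kills $f_n$, and writes $\chi_0\cdots\chi_{n-1}$ as a sum of the same kind. After $n+1$ such steps we get $1=0$.
\end{proof}

\subsection{A non-rigidity result}
\begin{thm}\label{thm:nonrigid}
For every $n\geq3$, there is an $\infty$-topos $\F$ with an autoequivalence $\alpha$ such that:
\begin{enumerate}
\item there is a functor $r:\D\to\F$ which is an equivalence on $ho_{n-2}$ and satisfies $\alpha r\simeq r$; in particular, $ho_{n-2}(\alpha)$ is equivalent to the identity;
\item there is an $n$-truncated semisimplicial object $Z_\bullet$ of $\F$ with $\alpha Z_\bullet\not\simeq Z_\bullet$.
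\end{enumerate}
\end{thm}
\begin{rmk}
Among stable $\infty$-categories, exotic equivalences of homotopy $m$-categories are known for arbitrarily large $m$ \cite{Pst}. The homotopy category of an $\infty$-topos sees much more, since a local system over any space is itself an object.

Our $\alpha$ is the tensor product with a line bundle $L$ on $X$ which is trivial on compact subsets. On ordinary sheaves this is detected at once, because $L$ is not the unit. We therefore twist the sheaves by a \emph{generic} gerbe, which forces every connected family of them to have compact support.
\end{rmk}

Fix $n\geq 3$, a space $X$ as in Lemma \ref{lm:class}, and $0\neq\xi\in H^n(X;\Q)$. Let $I$ be the poset of compact open subsets of $X$. A sheaf on $X$ with values in an $\infty$-topos is the same as a functor on $I\op$ taking finite disjoint unions to products.

We start with the base. Let $Y$ be the constant sheaf $K(\Z/2,2)$ on $X$, so that $Y(K)$ is an Eilenberg--Mac Lane space with $\pi_2=C(K,\Z/2)$ for $K\in I$. Put
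\[\E=\colim_{K\in I}\Ss_{/Y(K)},\]
the colimit being taken in $\PrL$ along the pullback functors. By \cite[Theorem 6.3.3.1]{HTT}, this is the cofiltered limit of the $\infty$-topoi $\Ss_{/Y(K)}$. Hence the constant objects $Y(K)$ of $\E$ have compatible tautological points $y_K$.

Let $F_K\in\E$ be the object of paths from the base point of $Y(K)$ to $y_K$. It is the image of the base point $*\to Y(K)$ under $\Ss_{/Y(K)}\to\E$. The functor $K\mapsto F_K$ is a sheaf on $X$, so it defines an object
\[G\in\E\otimes\Sh(X).\]
This is the object of paths between two sections of $Y$, so it is locally equivalent to $B\Z/2$. The base points also define a point $\omega:\E\to\Ss$, with $\omega(F_K)=\Omega Y(K)$.

For $U\in I$, let $\E'$ be the $\infty$-topos built in the same way from $X\setminus U$. Since $Y(K)=Y(U)\times Y(K\setminus U)$ for $K\supset U$, we have
\begin{equation}\label{eq:product}
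\E\simeq\Ss_{/Y(U)}\otimes\E'.
\end{equation}
In particular, $\E_{/F_U}\simeq\E'$.

\begin{lm}\label{lm:base}
The $F_K$ are connected and generate $\E$ under colimits. The $0$-truncated objects of $\E$, and those of each $\E_{/F_K}$, form the category of sets.
\end{lm}
\begin{proof}
The map $*\to Y(K)$ has connected fibers and generates $\Ss_{/Y(K)}$, which gives the first claim. Passing to $0$-truncated objects preserves colimits in $\PrL$, and each $Y(K)$ is simply connected. This gives the second claim for $\E$, and likewise for $\E_{/F_K}$ by \eqref{eq:product}.
\end{proof}

So every object of $\E$ is a coproduct of connected objects, and a map from a connected object to a coproduct lands in a unique summand. A connected object $B$ receives a map from some $F_K$, and every such map is an effective epimorphism. We define the compact set
\[\supp B=\bigcap\{K\in I\mid\map(F_K,B)\neq\emptyset\}.\]
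If there is a map $B'\to B$ of connected objects, then $\supp B'\supset\supp B$.

Next come the fibers. Let $R=\Q\oplus\Q[n-1]$ be the trivial square-zero extension. We regard objects of $\E$ as objects of $\E\otimes\Sh(X)$ by pullback. For $B\in\E$, let $p:B\times G\to B$ be the projection, and put
\[\M(B)=\{V\in\Mod_R(B\times G)\mid p_!V=0\}.\]
The functor $p_!$ commutes with $f^*$ and $f_!$ for all maps $f$ in $\E$. So $\M$ satisfies the hypotheses of Lemma \ref{lm:locus}, and we let $\F$ be the resulting $\infty$-topos. By the previous paragraph, $\F$ is the free completion under coproducts of its full subcategory $\F^c$ of pairs $(B,V)$ with $B$ connected.

By the projection formula, the symmetric monoidal $\infty$-category $\Mod_R(X)$ of sheaves of $R$-modules on $X$ acts on $\M$. It thus acts on $\F$, by $N\otimes(B,V)=(B,N\otimes V)$. For a compact subset $K\subset X$, let $R_K$ be the pushforward to $X$ of the constant sheaf on $K$. We say that $V$ is \emph{supported in $K$} if $V\to R_K\otimes V$ is an equivalence.

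\begin{lm}\label{lm:support}
If $B$ is connected, then every $V\in\M(B)$ is supported in $\supp B$.
\end{lm}
\begin{proof}
First let $B=F_K$. We show that $V$ vanishes over every $U\in I$ disjoint from $K$, so that it is supported in $K$. Write $\underline{Y(U)}$ for the constant sheaf on $U$ with value $Y(U)$. By \eqref{eq:product},
\[\E\otimes\Sh(U)\simeq\Sh(U)_{/\underline{Y(U)}}\otimes\E'.\]
The object $F_K$ comes from the second factor. The object $G$ comes from the first, where it is the fiber $H$ of the evaluation map $\underline{Y(U)}\to Y|_U$. So over $U$, the functor $p^*$ is the tensor product of $\E'_{/F_K}$ with the pullback functor
\[\Mod_R(\underline{Y(U)})\to\Mod_R(H).\]

Both $\underline{Y(U)}$ and $H$ have the form $K(\Lambda,2)$ for a sheaf $\Lambda$ of $\mathbb F_2$-vector spaces on $U$. For the first, $\Lambda$ is the constant sheaf $C(U,\Z/2)$, and for the second it is the kernel of the surjective evaluation map from this sheaf to $\Z/2$. Sheaves of $R$-modules on $K(\Lambda,2)$ are modules over $R[B\Lambda]$. As $2$ is invertible, $R[B\Lambda]\simeq R$; on a profinite set this can be checked on stalks. Thus pullback identifies both sides with $\Mod_R(U)$. Over $U$, the functor $p^*$ is therefore an equivalence. So is $p_!$, and $V$ vanishes there.

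For a general connected $B$, pullback along any map $F_K\to B$ is conservative, so $V$ is supported in every such $K$. It is then supported in their intersection, because $K\mapsto R_K$ turns finite intersections into tensor products and cofiltered intersections into filtered colimits.
\end{proof}

Finally we define $\alpha$. The identity component of $GL_1(R)$ is a $K(\Q,n-1)$. So $\xi$ classifies an invertible object $L\in\Mod_R(X)$, together with an identification of its sheaf $\pi_0$ with $\Q$. In the same way $2\xi$ classifies $L^{\otimes2}$. We put
\[\alpha=L\otimes-:\F\to\F.\]

For $K\subset X$ compact, let $P_L(K)$ be the component of $1\in C(K,\Q)$ in $\map(R,L\otimes R_K)$. It is the space of sections over $K$ of the $K(\Q,n-1)$-torsor classified by $\xi$, and its points trivialize $L$ over $K$. Since $K$ is profinite, $P_L(K)$ is a connected space whose only homotopy group is $\pi_{n-1}=C(K,\Q)$. On the other hand, $\lim_{K\in I\op}P_L(K)$ is the space of sections over $X$, which is empty. The same holds for $L^{\otimes2}$.

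\begin{proof}[Proof of Theorem \ref{thm:nonrigid}]
(1) For $A=(B,V)\in\F^c$, write $\supp A=\supp B$. Then $A\mapsto P_L(\supp A)$ is a functor $\F^c\to\Ss$. Let $r:\D^c\to\F^c$ be the left fibration it classifies. An object of $\D^c$ is an object $A$ together with a map $R\to L\otimes R_{\supp A}$ that trivializes $L$ over $\supp A$. This gives natural transformations of functors on $\D^c$
\[A\longrightarrow(L\otimes R_{\supp A})\otimes A\longleftarrow L\otimes A,\]
and both are equivalences by Lemma \ref{lm:support}. Hence $\alpha r\simeq r$.

The fibers of $r$ are $(n-2)$-connected. So $r$ is essentially surjective, and induces maps with $(n-3)$-connected fibers on mapping spaces. Both properties pass to free completions under coproducts, whose mapping spaces are products of coproducts of the original ones. We obtain a functor $r:\D\to\F$ which is an equivalence on $ho_{n-2}$. It still satisfies $\alpha r\simeq r$, since both sides preserve coproducts.

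(2) We first build a functor $K\mapsto A_K$ from $I\op$ to $\F^c$. Let $G^K$ be the object which agrees with $G$ over $K$ and is terminal over $X\setminus K$, that is, the sheaf $K'\mapsto F_{K\cap K'}$. Restriction gives maps $F_K\to G^K\leftarrow G$, natural in $K$. Let $Q_K$ be their pullback. The map $Q_K\to F_K\times G$ is an equivalence over $X\setminus K$. Over $K$ it is a base change of the diagonal of $G$, hence a double cover. Put
\[V_K=\operatorname{fib}(R[Q_K]\to R)\in\Mod_R(F_K\times G).\]
This is the sign sheaf of the double cover over $K$, and zero elsewhere. We have $p_!V_K=0$, because $Q_K\to F_K$ is an equivalence over $K$ and $R[B\Z/2]\simeq R$. So we may take $A_K=(F_K,V_K)$. For $k\leq n$, we put
\[Z_k=\coprod_{K_0\subset\dots\subset K_k}A_{K_k},\]
where the coproduct is over the $k$-simplices of the nerve of $I$. The face maps delete an entry of the chain.

To tell $Z_\bullet$ from $\alpha Z_\bullet$, we define a functor $\Psi:\F\to\Mod_R(X)$. Write $\omega$ also for the induced functor $\E\otimes\Sh(X)\to\Sh(X)$. With $t:\omega(B\times G)\to X$ the map to the terminal object, put
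\[\Psi(B,V)=t_!\,\omega(V\otimes V).\]
The projection formula gives $\Psi\alpha\simeq L^{\otimes2}\otimes\Psi$.

Moreover $\Psi(A_K)\simeq R_K$. Indeed, the square of a sign sheaf is canonically trivial, and $\omega(F_K\times G)$ is the constant sheaf on the rationally acyclic space $BC(K,\Z/2)\times B\Z/2$. These equivalences are compatible with restriction in $K$. They are automatically coherent, since both functors of $K$ are obtained by extension of scalars from their analogues over $\Q$, which take values in ordinary sheaves of vector spaces.

Let $\Theta=\Omega^\infty\Gamma(X,\Psi(-)):\F\to\Ss$. The components of any $n$-truncated semisimplicial object of $\F$ form a diagram $J\to\F^c$, where $J$ is the category of elements of its $\pi_0$. Call the object \emph{unobstructed} if
\[\pi_0\lim_J\Theta\to\lim_J\pi_0\Theta\]
is surjective. This property is invariant under equivalence.

For both $Z_\bullet$ and $\alpha Z_\bullet$, the objects of $J$ are the chains in $I$ with at most $n+1$ entries, and the morphisms go from a chain to its faces. The diagram $J\to\Ss$ factors through the functor $\max:J\to I\op$. For $Z_\bullet$ it is given by $K\mapsto\Omega^\infty\Gamma(K,R)$. The unit $\Q\to R$ gives a natural section of the map from this space to its $\pi_0$, so $Z_\bullet$ is unobstructed.

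For $\alpha Z_\bullet$ the diagram is given by $K\mapsto\Omega^\infty\Gamma(K,L^{\otimes2})$. We claim that the constant family $1\in\lim_J\pi_0\Theta$ does not lift. With $P=P_{L^{\otimes2}}$, its space of lifts is
\[\lim_JP\circ\max\simeq\map_{\Psh(I)}(\max\nolimits_!(*),P).\]
The value of the left Kan extension $\max_!(*)$ at $K$ is the classifying space of the category of chains whose last entry contains $K$. Deleting the entries that do not contain $K$ deforms this category onto the category of chains in $I_{\supset K}$. The classifying space of the latter is the $n$-skeleton of the fat realization of the nerve of $I_{\supset K}$. That nerve is contractible, so $\max_!(*)$ has $(n-1)$-connected values.

As $P$ has $(n-1)$-truncated values, the space of lifts is $\map(*,P)=\lim_{I\op}P$, which is empty. So $\alpha Z_\bullet$ is obstructed, and $\alpha Z_\bullet\not\simeq Z_\bullet$.
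\end{proof}

\subsection{Assembling the model}
We can now prove the main theorem.

\begin{thm}\label{thm:main}
Let $D$ be a closed type of HoTT. There are only finitely many $n$ for which one can construct in HoTT an embedding $\SST_n\to D$, or a map $\SST_n\to D$ with a retraction.
\end{thm}
\begin{proof}
For $n\geq3$, take $(\F_n,\alpha_n,r_n)$ as in Theorem \ref{thm:nonrigid}. Make each $\F_n$ logical as in Example \ref{ex:topos}, with $\kappa_0$ so large that the diagrams $Z_\bullet$ have $0$-small matching maps. Put
\[\F=\prod_{n\geq3}\F_n,\qquad\G=\colim_k\prod_{n\geq k}\F_n.\]
By Lemma \ref{lm:limits} these are logical, and so is the functor $q:\F\to\G$. The $\alpha_n$ induce compatible logical autoequivalences $\alpha$ of both.

The $r_n$ induce a functor $r:\colim_k\prod_{n\geq k}\D_n\to\G$. It is essentially surjective. It is fully faithful too, because for each $j$ almost all the $r_n$ induce equivalences on the $j$-truncations of mapping spaces. Since $\alpha r\simeq r$, we get a natural equivalence
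\[\eta:\alpha\simeq\id_\G.\]

Let $\F^\alpha$ be the equalizer of $\alpha$ and the identity. Its objects are pairs $(A,\varphi)$ with $\varphi:\alpha A\simeq A$. Define $\G^\alpha$ in the same way. The forgetful functor $\G^\alpha\to\G$ has the section $A\mapsto(A,\eta_A)$. This section is logical, and so is $\F^\alpha\to\G^\alpha$, because the forgetful functor creates all the structure. By Lemma \ref{lm:limits}, the pullback
\[\Hh=\F^\alpha\times_{\G^\alpha}\G\]
is logical. An object of $\Hh$ is a pair $(A,\varphi)$ together with a homotopy $q(\varphi)\simeq\eta_{qA}$.

For $(A,\varphi)\in\F^\alpha$, let $\theta_n$ be the permutation of $\pi_0\map_{\F_n}(1,A_n)$ given by
\[\theta_n(x)=\varphi_n\circ\alpha_n(x).\]
It is natural in $(A,\varphi)$. We make two observations about it.

\emph{For every object $A$ of $\Hh$, almost all the $\theta_n$ are trivial.} Otherwise, there are points $x_n$ with $\theta_n(x_n)\neq x_n$ for all $n$ in some infinite set. Let $O\in\F$ have components $1$ on this set and $\emptyset$ elsewhere, so that the $x_n$ form a map $x:O\to A$. In $\G$, naturality of $\eta$ gives
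\[\varphi\circ\alpha(x)\simeq\eta_A\circ\alpha(x)\simeq x\circ\eta_O.\]
As $O$ is subterminal, $\eta_O$ is the unique map $\alpha O\to O$. A homotopy in $\G$ exists at some stage $k$ of the colimit. So $\theta_n(x_n)=x_n$ for all $n\geq k$ in our set, which is a contradiction.

\emph{For the object $S_n$ of $\Hh$, the permutation $\theta_n$ is not trivial.} The functor $\Hh\to\F_n$ is logical, so it sends $S_n$ and $T_\bullet$ to their namesakes. The diagram $T_\bullet\to S_n$ lives in $\Hh$, so it comes with an equivalence $\alpha_nT_\bullet\simeq T_\bullet$ covering $\varphi_n:\alpha_nS_n\simeq S_n$. For $x:1\to S_n$ in $\F_n$, it follows that
\[\theta_n(x)^*T_\bullet\simeq\alpha_n(x^*T_\bullet).\]
If $x$ classifies the diagram $Z_\bullet$ of Theorem \ref{thm:nonrigid}, then $\theta_n(x)\neq x$.

Now interpret HoTT in $\Hh$, by Proposition \ref{prop:interpret}. A map as in the statement gives a morphism $S_n\to D$ in $\Hh$ which is a monomorphism or has a retraction. In both cases it is injective on $\pi_0\map_{\F_n}(1,-)$. By the second observation, $\theta_n$ is then nontrivial for $D$. By the first, this happens for only finitely many $n$.
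\end{proof}

\begin{cor}\label{cor:main}
None of the following can be defined in HoTT, even if the maps required for each $n$, or for each $A$, may be constructed separately.
\begin{enumerate}
\item A family $S:\N\to\U_j$ with an equivalence $S(n)\simeq\SST_n$ for each numeral $n$.
\item A type $\SST$ with, for each $n$, a map $\SST\to\SST_n$ that has a section.
\item A function $\mathsf{ev}:\N\to\U_j$ with an equivalence $\mathsf{ev}(\ulcorner A\urcorner)\simeq A$ for each closed type $A$ built from $\U_0$, $1$, $\Sigma$ and $\Pi$. Here $\ulcorner A\urcorner$ is the G\"odel number of $A$.
\end{enumerate}
\end{cor}
A type of untruncated semisimplicial types would be an example of (2), with sections given by extension by empty types.
\begin{proof}
In (1), each $S(n)$ embeds in $\sum_{k:\N}S(k)$, because $\N$ is a set. Statement (2) is immediate. In (3), the function $n\mapsto\ulcorner\SST_n\urcorner$ is primitive recursive, hence definable, and composing it with $\mathsf{ev}$ gives a family as in (1).
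\end{proof}

\subsection{On classical axioms}
The proof of Theorem \ref{thm:main} applies to any extension of HoTT by axioms that hold in $\Hh$. This includes the classical axioms.

\begin{cor}\label{cor:classical}
Theorem \ref{thm:main} and Corollary \ref{cor:main} remain true if one adds excluded middle, propositional resizing and the axiom of choice, as stated in \cite[Chapter 3]{HoTT}, for all universes.
\end{cor}
\begin{proof}
We first work in $\F_n$. Consider a morphism $(B',V')\to(B,V)$, and let $W$ be the fiber of $V'\to f^*V$. For the diagonal of this morphism, the corresponding fiber is $\Omega W$. If the morphism is truncated, some iterated diagonal is an equivalence, and so $W=0$. Thus truncated objects over $(B,V)$ are the same as truncated objects over $B$.

By Lemma \ref{lm:base}, it follows that every monomorphism of $\F_n$ is the inclusion of a summand. It also follows that every object is covered by objects $(F_K,0)$, over which the $0$-truncated objects are just sets. Let $A_2\to A_1\to A_0$ be $0$-truncated morphisms, the first being an effective epimorphism. Then $A_2\to A_1$ has a section over each $(F_K,0)\to A_0$. So its dependent product along $A_1\to A_0$ covers $A_0$. These two facts are excluded middle and the axiom of choice in $\F_n$.

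The functor $\Hh\to\prod_n\F_n$ is logical and conservative. Excluded middle says that $P\sqcup\neg P\to A$ is an equivalence for each monomorphism $P\to A$, so it holds in $\Hh$. It implies resizing. It also identifies propositional truncation with double negation, so our functor preserves and reflects effective epimorphisms. Hence the axiom of choice holds in $\Hh$ as well.
\end{proof}

\begin{warn}
We make no claim about the extensions of HoTT by Whitehead's principle, or by the axiom that every type is covered by a set. Both fail in the $\infty$-topoi $\F_n$.
\end{warn}

\appendix
\section{On strict models}
This appendix proves Proposition \ref{prop:interpret}. The plan is to embed $C$ in its presheaves, where a strict model is available, and to keep only the representable types. Cherradi \cite{Che} takes this approach to locally cartesian closed $\infty$-categories. The Yoneda embedding does not preserve inductive types, so these need a further argument.

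Enlarging the universe, we may assume that $C$ is small. Present it by a simplicial category, and let $\mathfrak E$ be the category of enriched simplicial presheaves with the injective model structure. It presents $\Psh(C)$. We use the following case of Shulman's theorem.

\begin{thm}[{\cite[Sections 5, 6 and 8]{Shu}}]\label{thm:shulman}
The category $\mathfrak E$ is a Grothendieck $1$-topos, and its cofibrations are the monomorphisms. Let $\lambda_0<\lambda_1<\cdots$ be sufficiently large inaccessible cardinals. For each $i$ there is a univalent fibration over a fibrant object $\mathbf V_i$, whose strict pullbacks are the fibrations with $\lambda_i$-small fibers. With fibrations as type families, $\mathfrak E$ interprets Martin-L\"of type theory with $\Pi$-types, function extensionality, $\Sigma$-types, a unit type, identity types, and univalent universes $\mathbf V_i$ closed under these.
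\end{thm}

We first cut down the universes. The Yoneda image of $\widetilde U_i\to U_i$ is classified by a map from the presheaf represented by $U_i$ to $\mathbf V_i$. At $c\in C$, this map sends an $i$-small object of $C_{/c}$ to its image in $\Psh(C)_{/c}$. It is an inclusion of components, since the Yoneda embedding is fully faithful. Let $\mathbf U_i\subset\mathbf V_i$ be the strict subobject formed by these components.

\begin{lm}\label{lm:sub}
The $\mathbf U_i$ form an increasing sequence of univalent universes closed under $\Pi$, $\Sigma$, unit and identity types. Each is represented by $U_i$, and is an element of the next.
\end{lm}
\begin{proof}
An objectwise inclusion of components lifts against trivial cofibrations. So $\mathbf U_i\to\mathbf V_i$ is a fibration, and $\mathbf U_i$ is fibrant. The inclusion is an embedding, so univalence is inherited.

A map to $\mathbf V_i$ lands in $\mathbf U_i$ exactly when the family it classifies is, over each representable presheaf, represented by an $i$-small morphism. The Yoneda embedding preserves finite limits and dependent products. By Definition \ref{defn:logical}(2), the operations on $\mathbf V_i$ therefore restrict to $\mathbf U_i$, with all their equations. So do the lifting maps between universes. The last claim follows from Definition \ref{defn:logical}(3).
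\end{proof}

We turn to inductive types. Over an object $\Gamma$ of parameters, the point constructors of an inductive type make it a strict algebra for an endofunctor $\Phi$ of $\mathfrak E_{/\Gamma}$. For the empty type, sums, natural numbers, $W$-types and pushouts, $\Phi(Z)$ is respectively
\[\emptyset,\qquad A\sqcup B,\qquad1\sqcup Z,\qquad\sum_{a:A}Z^{B(a)},\qquad A\sqcup B,\]
where $\sqcup$ is the coproduct of the $1$-topos $\mathfrak E$.

The next lemma is a cofibrant replacement of algebras. It adapts the method of Lumsdaine and Shulman \cite{LS}, using uniform trivial fibrations as in \cite{GS} in place of fibrant replacement. The advantage is that this commutes with base change.

\begin{lm}\label{lm:cofibrant}
Let $E$ be a $\Phi$-algebra, and suppose that $E$, $A$ and $B$ have $\lambda_i$-small fibers over $\Gamma$. There is a map of $\Phi$-algebras $\widehat E\to E$ which is a trivial fibration with $\lambda_i$-small fibers, and which has the following property. After any base change in $\Gamma$, every map of $\Phi$-algebras $Q\to\widehat E$ which is a trivial fibration has a section that is a map of $\Phi$-algebras.
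\end{lm}
\begin{proof}
For $Z\in\mathfrak E_{/E}$, let $Z^+$ be its partial map classifier in this $1$-topos. The unit $Z\to Z^+$ is a monomorphism into an injective object. So $Z\to E$ is a trivial fibration exactly when the unit has a retraction.

Consider the accessible pointed endofunctor $Z\mapsto Z^+\sqcup\Phi Z$ of $\mathfrak E_{/E}$, where $\Phi Z$ maps to $E$ through $\Phi E$. Its algebras are the $\Phi$-algebras over $E$ equipped with such a retraction. Let $\widehat E$ be the initial one, given by Kelly's transfinite construction \cite{Kel}. Base change along $\Gamma'\to\Gamma$ commutes with the endofunctor and with colimits, so it preserves this construction. When $\Gamma'$ is $\lambda_i$-small, the construction stops before the inaccessible $\lambda_i$. Hence $\widehat E$ has $\lambda_i$-small fibers.

Given $Q\to\widehat E$ as in the statement, lift the composite $Q^+\to\widehat E^+\to\widehat E$ to a map $Q^+\to Q$ extending the identity of $Q$. This is possible because $Q\to Q^+$ is a monomorphism. Now $Q\to\widehat E$ is a map of algebras for the pointed endofunctor, so it has a section by initiality.
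\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:interpret}]
Interpret $\U_i$ by $\mathbf U_i$. By Lemma \ref{lm:sub}, it remains to interpret the inductive types. We give their formers, constructors and eliminators as constants, defined in the universal context, so that stability under substitution is automatic.

Fix an inductive type former and a level $i$. Let $\Gamma$ be the type of its parameters; for pushouts, this is the type of spans in $\mathbf U_i$. It is representable by Lemma \ref{lm:sub}. Form the corresponding initial algebra in the slice of $C$ over the representing object. Its Yoneda image is a family $E:\Gamma\to\mathbf U_i$ equipped with the required constructors.

The type of homomorphisms from $E$ to any algebra in any $\mathbf U_j$ is contractible. Indeed, this can be checked over representable presheaves. There it is the universal property in a slice of $C$, which is stable under base change. So $E$ is homotopy-initial.

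Apply Lemma \ref{lm:cofibrant} to $E$. The fibration $\widehat E\to\Gamma$ is classified by a map to $\mathbf V_i$, which lands in $\mathbf U_i$ because $\widehat E\simeq E$. We take $\widehat E$ as our inductive type. Its point constructors are its $\Phi$-algebra structure, and we lift the path constructor, if there is one, from $E$. Then $\widehat E$ is homotopy-initial too. So it satisfies the induction principle for families in each $\mathbf U_j$, with propositional computation rules \cite{AGS,Soj}.

It remains to make the rules for point constructors strict. Work in the context of a family $P:\widehat E\to\mathbf U_j$ equipped with the data for an induction. These data make $\sum_xP(x)$ a $\Phi$-algebra over $\widehat E$. Let $g$ be the section given by the induction principle, and let $\beta$ be the paths witnessing its computation rules on point constructors. Put
\[Q=\sum_{x:\widehat E}\ \sum_{u:P(x)}(g(x)=u).\]
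This is a $\Phi$-algebra over $\sum_xP(x)$: on the last entry, a constructor acts by concatenating $\beta$ with the path induced by the paths given for its recursive arguments. The map $Q\to\widehat E$ is a trivial fibration. By Lemma \ref{lm:cofibrant}, it has a section $x\mapsto(x,\widehat g(x),h(x))$ which is a strict map of algebras. So $\widehat g$ computes judgmentally on point constructors.

For pushouts, the homotopy $h$ from $g$ to $\widehat g$ equals $\beta$ on point constructors. Its naturality along the path constructor then turns the propositional computation rule for $g$ into the one for $\widehat g$. This completes the interpretation.

Finally, the families $A_0,\dots,A_{n-1}$ define a Reedy fibrant diagram over $\SST_{n-1}$. The type $M_n$ is its strict matching object, which is therefore its matching object in $\Psh(C)$. So $\SST_n$ satisfies the recursion that defines $S_n$. As the Yoneda embedding preserves finite limits and dependent products, $\SST_n$ is represented by $S_n$.
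\end{proof}

\end{document}
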